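\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\usepackage[shortlabels]{enumitem}

\newcommand{\eps}{\varepsilon}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\err}{err}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}{Problem}

\title{Refuting isomorphisms between dense random graphs\\ far from the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For constant~$p$, a given graph with~$n \gg \log N$ vertices is very unlikely to be an induced subgraph of~$G_{N,p}$. We show that this remains hard to certify for resolution-based search, even far above the logarithmic threshold. With high probability, for every $n$-vertex pattern,
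(i)~regular resolution needs length~$N^{\Omega(\log N)}$ whenever~$n \le N^{1-\eps}$, which is best possible up to the constant in the exponent, and
(ii)~general resolution needs superpolynomial length whenever~$n = N^{o(1/\log\log N)}$.
Both bounds extend to the maximum common induced subgraph problem.

These results give a rigorous counterpart to experiments of McCreesh, Prosser, Solnon and Trimble. For complete patterns, (i)~proves the refutation version of the planted clique conjecture for regular resolution, in a range that extends well past~$\sqrt{N}$. The proofs combine a pseudorandom property of arbitrary vertex sets with (a)~a dyadic merging argument and (b)~random thresholds and a potential that survives forgetting.
\end{abstract}

\section{Introduction}
McCreesh, Prosser, Solnon and Trimble~\cite{MPST} ran solvers for the induced subgraph isomorphism problem on pairs of independent random graphs, and reported two phenomena. The first is a phase transition in the \emph{answer}. It is now well understood. Extending work of Chatterjee and Diaconis~\cite{CD}, Surya, Warnke and Zhu~\cite[Theorem~1]{SWZ} proved for constant~$p_1,p \in (0,1)$ and~$a:=p^{-p_1}(1-p)^{p_1-1}$ that
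\begin{equation}\label{eq:SWZ}
\Pr\bigl(G_{N,p} \text{ contains an induced copy of } G_{n,p_1}\bigr) \to
\begin{cases} 1 & \text{if } n-2\log_a N \to -\infty,\\ 0 & \text{if } n-2\log_a N \to \infty.\end{cases}
\end{equation}
The second phenomenon concerns the \emph{running time}. Random constraint problems are usually expected to become easy once they are heavily over-constrained. Here, for edge-probabilities away from~$0$ and~$1$, the instances stayed hard when the pattern was made much too large to fit.

In this paper we study the second phenomenon. A solver that answers `no' has produced a proof that no copy exists, so lower bounds on proof length limit the solver whatever its heuristics are. We have three main results:
\begin{itemize}
\itemsep 0.125em
\item For regular resolution, enlarging the pattern from the threshold up to~$N^{1-\eps}$ vertices changes the logarithm of the shortest proof length by at most a constant factor; see Theorem~\ref{thm:regular} and Corollary~\ref{cor:random}.
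\item For general resolution, no polynomial-length proof exists for patterns with~$N^{o(1/\log\log N)}$ vertices; see Theorem~\ref{thm:general}.
\item The same bounds apply to certifying even very crude upper bounds on the size of the maximum common induced subgraph; see Corollary~\ref{cor:common}.
\end{itemize}
Throughout, logarithms without a base are natural, and whp means with probability tending to one as~$N \to \infty$.

\subsection{Induced subgraph isomorphism problem: regular resolution}\label{sec:intro:regular}
Let~$H$ be a graph on~$[n]$, and let~$G$ be a graph on a set~$V$ of~$N$ vertices. A \emph{pair}~$(j,v) \in [n]\times V$ has \emph{index}~$j$ and \emph{vertex}~$v$. Two distinct pairs~$(i,u)$ and~$(j,v)$ \emph{conflict} if~$i=j$, if~$u=v$, or if exactly one of~$ij \in E(H)$ and~$uv \in E(G)$ holds. The standard encoding~$\Iso(H,G)$ has a variable~$x_{j,v}$ for each pair, and consists of
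\begin{align*}
&\text{the \emph{existence clauses}} && \textstyle\bigvee_{v \in V} x_{j,v} && \text{for all } j \in [n],\\
&\text{the \emph{conflict clauses}} && \neg x_{i,u} \vee \neg x_{j,v} && \text{for all conflicting pairs } (i,u),(j,v).
\end{align*}
It is satisfiable if and only if~$G$ contains an induced copy of~$H$. For~$H=K_n$ it is the usual (unary) clique formula.

A \emph{resolution refutation} is a sequence of clauses that ends with the empty clause, in which each clause either belongs to the formula or is the \emph{resolvent}~$B \vee B'$ of two earlier clauses~$B \vee x$ and~$B' \vee \neg x$, its \emph{premises}. The \emph{length} is the number of clauses. The refutation is \emph{regular} if no variable is resolved twice along a path that goes repeatedly from a clause to one of its premises. Backtracking search with forward checking yields regular, and in fact tree-like, refutations. Regular refutations may also reuse derived clauses, and they capture several clique algorithms used in practice~\cite{ABRLNR}.

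Our first result says that whp one random target is hard for all patterns at once.

\begin{thm}[Regular resolution]\label{thm:regular}
Let~$p,\eps \in (0,1)$ be constants. There is~$c=c(p,\eps)>0$ such that whp~$G=G_{N,p}$ has the following property. For every graph~$H$ with~$n \le N^{1-\eps}$ vertices, every regular resolution refutation of~$\Iso(H,G)$ has length at least~$N^{c\log N}$.
\end{thm}

The closest earlier result is due to Atserias, Bonacina, de~Rezende, Lauria, Nordstr\"om and Razborov~\cite[Theorem~4.1]{ABRLNR}. For~$H=K_n$ with~$n \le N^{1/4-\eps}$, and~$p=N^{-2\xi/(n-1)}$ with~$\xi>1$, they proved the lower bound~$N^{\Omega(n/\xi^2)}$. For constant~$p$ this reads~$N^{\Omega((\log N)^2/n)}$. It is optimal within a constant factor of the threshold, but gives nothing superpolynomial once~$n \ge (\log N)^2$. Theorem~\ref{thm:regular} shows that there is no such decay.

The case~$H=K_n$ and~$p=1/2$ is of independent interest. In its refutation form, the planted clique conjecture asserts that time~$N^{\Omega(\log N)}$ is needed to certify that~$G_{N,1/2}$ has no clique of size~$N^{1/2-\eps}$. For the unary encoding, bounds of this type were known for tree-like resolution (see~\cite{BGL}) and, for~$n \le N^{1/67}$, for Sherali--Adams with polynomially bounded coefficients~\cite{DPR}. Theorem~\ref{thm:regular} proves the conjecture for regular resolution. It also covers~$\sqrt N \ll n \le N^{1-\eps}$, where eigenvalues give a polynomial-time certificate.

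For random patterns, Theorem~\ref{thm:regular} matches exhaustive search.

\begin{cor}[Random patterns]\label{cor:random}
Let~$p_1,p,\eps \in (0,1)$ be constants, and suppose that~$n-2\log_a N \to \infty$ and~$n \le N^{1-\eps}$. For independent random graphs~$G_{n,p_1}$ and~$G_{N,p}$, whp the shortest regular resolution refutation of~$\Iso(G_{n,p_1},G_{N,p})$ has length~$N^{\Theta(\log N)}$.
\end{cor}
\begin{proof}
Only the upper bound needs proof. Let~$k:=\min\{n,\lceil 3\log_a N\rceil\}$. By~\eqref{eq:SWZ}, whp the subgraph of~$G_{n,p_1}$ induced by~$[k]$ has no induced copy in~$G_{N,p}$. Trying all images of~$1,\ldots,k$ gives a decision tree with~$N^{O(k)}$ nodes, in which each leaf falsifies a clause and no branch repeats a variable. Such a tree yields a regular refutation of at most the same length.
\end{proof}

\subsection{Induced subgraph isomorphism problem: general resolution}
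Clause learning with restarts produces resolution refutations that need not be regular~\cite{BKS}. Our second result removes the regularity assumption. It is stated in terms of
\begin{equation}\label{def:kappa}
\kappa=\kappa(n,N):=\frac{\log N}{(\log n+\log\log N)\log\log N}.
\end{equation}

\begin{thm}[General resolution]\label{thm:general}
Let~$p \in (0,1)$ be a constant. There are~$c,\kappa_0>0$, depending only on~$p$, such that whp~$G=G_{N,p}$ has the following property. For every graph~$H$ with~$n$ vertices and~$\kappa(n,N) \ge \kappa_0$, every resolution refutation of~$\Iso(H,G)$ has length at least~$N^{c\log\kappa}$.
\end{thm}

The length is thus superpolynomial for all~$n=N^{o(1/\log\log N)}$, and it is~$N^{\Omega(\log\log N)}$ for all~$n \le \exp\bigl((\log N)^{1-\eps}\bigr)$. To our knowledge, for constant~$p$ and~$n \ge (\log N)^2$ no superpolynomial bound was known before, even for regular resolution. Theorem~\ref{thm:general} does fall short of what we expect to be true: its exponent is smaller than~$\log N$, and it does not reach~$n=N^{\eps}$; see Problem~\ref{prb:general}.

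Earlier bounds for clique formulas in general resolution concern other regimes. Those of Beame, Impagliazzo and Sabharwal~\cite{BIS} and of Pang~\cite{Pang} are superpolynomial only for~$p \to 1$, and Atserias~\cite{Atserias} constructs worst-case instances. Strong average-case bounds are also known for the binary encoding~\cite{LPRT,DEGJR}, and for tree-like semantic systems~\cite{DEGR}. The binary encoding can be much harder to refute, because its clauses cannot describe arbitrary sets of vertices.

\subsection{Maximum common induced subgraph problem}
The maximum common induced subgraph of independent random graphs~$G_{N,p_1}$ and~$G_{N,p}$ whp has size~$I_N=\Theta(\log N)$, concentrated on two values~\cite{CD,SWZ}. Gamarnik, R\'acz and Schoenbach~\cite{GRS} showed for~$p_1=p=1/2$ that online algorithms cannot find common subgraphs of much more than half this size. Our results address the opposite task of certifying~$I_N<n$.

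For graphs~$G_1,G_2$ on~$[N]$, let~$\Com_n(G_1,G_2)$ have variables~$y_{j,u}$ and~$x_{j,v}$ with~$j \in [n]$ and~$u,v \in [N]$. Its clauses state in the usual way that~$y$ and~$x$ each describe an injection~$[n] \to [N]$. In addition, it contains~$\neg y_{i,u}\vee\neg y_{j,u'}\vee\neg x_{i,v}\vee\neg x_{j,v'}$ whenever~$i \ne j$, $u \ne u'$, $v \ne v'$, and exactly one of~$uu' \in E(G_1)$ and~$vv' \in E(G_2)$ holds.

\begin{cor}[Common induced subgraphs]\label{cor:common}
Under the respective assumptions on~$n$, the lower bounds of Theorems~\ref{thm:regular} and~\ref{thm:general} whp hold for~$\Com_n(G_1,G_{N,p})$, simultaneously for all graphs~$G_1$ on~$[N]$.
\end{cor}
\begin{proof}
Setting~$y_{j,u}:=\ind{u=j}$ turns the formula into~$\Iso(H,G_{N,p})$, where~$H$ is the subgraph of~$G_1$ induced by~$[n]$. Fixing variables does not increase the length of the shortest resolution refutation, nor of the shortest regular one (see~\cite[Section~2]{ABRLNR}).
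\end{proof}

\subsection{Intuition and proof heuristics}
We read a refutation backwards, as a strategy for querying variables in which the current clause records the answers that are still remembered. We must answer the queries so that no clause of the formula is ever falsified. Any set of~$\Theta(\log N)$ placed vertices, with a small enough constant, can be extended. The difficulty is that a large pattern offers the refutation many more vertices than we could ever place at the same time.

\subsubsection{Regular resolution}
As in~\cite{ABRLNR}, which builds on~\cite{Haken,RWY}, we answer~$1$ with a small probability whenever this causes no conflict, and we take a union bound over pairs of clauses. The resulting path ends with an index~$j$ for which all vertices have been ruled out. Almost all of them were ruled out by a conflict with a remembered vertex. The remembered vertices can change up to~$n$ times, however, and for large~$n$ every vertex of~$G$ conflicts with one of them.

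The new step is to merge the resulting segments of the path along a balanced binary tree. The set of vertices ruled out during an interval is determined by two clauses. If the refutation is short, then this set is correlated with only a few of the vertices that we placed, and we can discard all the others. So the number of relevant vertices does not grow under merging. We pay only a small relative error at each of the~$O(\log n)$ levels of the tree.

\subsubsection{General resolution}
Without regularity, a refutation can forget an inconvenient answer and ask again, which defeats the random strategy. We instead place a pattern vertex only when its set of candidates becomes smaller than a threshold. We choose its image to avoid the candidate sets that are much smaller still, using a potential in the spirit of Erd\H{o}s and Selfridge~\cite{ES}. The potential is supermodular, so one test at the time of placement remains valid after any later forgetting.

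This leaves candidate sets that are only slightly below the threshold. We make these rare by choosing the thresholds at random, adapting Razborov's pigeon filter lemma~\cite{Razborov}; see~\cite{Pang} for a related approach to cliques. Each index then contributes a factor of roughly~$1/\kappa$ to the union bound. For~$\kappa$ to be large, `slightly' must mean a polylogarithmic factor. We therefore cannot afford the factor~$N^{\Theta(1)}$ that adjacency to the placed vertices would naively cost, and the next lemma removes it.

\subsubsection{Pseudorandom properties of random graphs}\label{sec:pseudo}
Given~$p$ and a constant~$\gamma \in (0,1/25]$, define
\begin{equation}\label{def:w}
q:=\min\{p,1-p\} \qquad\text{and}\qquad w:=16\Bigl\lfloor \frac{\gamma\log N}{16\log(2/q)}\Bigr\rfloor ,
\end{equation}
so that~$w=\Theta(\log N)$ and~$(2/q)^w \le N^\gamma$. A \emph{type} is a function~$\sigma:U \to \{0,1\}$ with~$U \subseteq V$, and its size is~$|\sigma|:=|U|$. We write~$\sigma|_T$ for its restriction to~$U \cap T$. Let
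\[
V(\sigma):=\bigl\{v \in V\setminus U : \ind{uv \in E(G)}=\sigma(u) \text{ for all } u \in U\bigr\},
\qquad
\pi(\sigma):=p^{|\sigma^{-1}(1)|}(1-p)^{|\sigma^{-1}(0)|}.
\]
Note that~$\pi(\sigma) \ge N^{-\gamma}$ when~$|\sigma| \le w$. For~$Z \subseteq V$ define
\begin{equation}\label{def:f}
f(Z,\sigma):=\frac{|Z \cap V(\sigma)|}{\pi(\sigma)N}
\qquad\text{and}\qquad
\err(Z):=N^{-2\gamma}\,\frac{|Z|}{N}+N^{12\gamma-1}.
\end{equation}
For a typical~$\sigma$ we expect~$f(Z,\sigma) \approx |Z|/N$. This fails if, say, $Z$ is the neighborhood of a vertex in~$U$. The following lemma says that a short list of \emph{special} vertices accounts for all such failures. It is a two-sided version of the `mostly neighbour-dense' property from~\cite{ABRLNR}, and we prove it in Appendix~\ref{apx:pseudo}.

\begin{lemma}[Special vertices]\label{lem:special}
Let~$p \in (0,1)$ and~$\gamma \in (0,1/25]$ be constants. Then whp~$G=G_{N,p}$ satisfies the following:
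\begin{enumerate}[(i)]
\itemsep 0em
\item Every type~$\sigma$ with~$|\sigma| \le w$ satisfies~$f(V,\sigma) \ge 1/2$.
\item For every~$Z \subseteq V$ there is a set~$\Sp(Z) \subseteq V$ of size at most~$N^{8\gamma}$ such that
\begin{equation}\label{eq:special}
\bigl|f(Z,\sigma)-f(Z,\sigma|_{\Sp(Z)})\bigr| \le \err(Z) \qquad \text{for all types~$\sigma$ with~$|\sigma| \le w$.}
\end{equation}
\end{enumerate}
\end{lemma}

We use no other property of~$G$. Once~$G$ is given, we fix one choice of~$\Sp(Z)$ for every~$Z$.

Types enter as follows. For a set~$R$ of pairs, let~$\dom R$ be its set of indices. If the pairs in~$R$ have distinct vertices and~$j \notin \dom R$, then~$\sigma_j(R)$ denotes the type given by~$u \mapsto \ind{ij \in E(H)}$ for~$(i,u) \in R$. Thus~$V(\sigma_j(R))$ is the set of all~$v$ such that~$(j,v)$ conflicts with no pair in~$R$.

\section{Regular resolution: Proof of Theorem~\ref{thm:regular}}\label{sec:regular}
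Set~$\gamma:=\eps/25$, let~$G$ satisfy Lemma~\ref{lem:special}, and let~$N$ be large. Define
\[
r:=\lfloor w/3\rfloor, \qquad \rho:=N^{3\gamma-1}, \qquad t:=\lceil 2\rho^{-1}\log N\rceil.
\]
Fix a graph~$H$ with~$n \le N^{1-\eps}$ vertices. Suppose that~$\Iso(H,G)$ has a regular refutation of length~$S \le N^{\eps r/5}$. We shall derive a contradiction, which proves the theorem because~$r=\Theta(\log N)$. For a clause~$C$, write
\[
O(C):=\{(j,v) : \neg x_{j,v} \in C\} \qquad\text{and}\qquad Z_j(C):=\{v : x_{j,v} \in C\}.
\]

\subsection{A random path through the refutation}
For each pair~$(j,v)$ toss an independent coin~$\xi_{j,v} \in \{0,1\}$ with~$\Pr(\xi_{j,v}=1)=\rho$. We build a path~$C_0,C_1,\ldots$ that starts at the empty clause. If~$C_s$ was derived by resolving on~$x_{j,v}$, then step~$s$ \emph{queries} the pair~$(j,v)$. The query is \emph{free} if
\begin{itemize}
\itemsep 0em
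\item no pair that was previously answered~$1$ has index~$j$ or vertex~$v$, and
\item $(j,v)$ conflicts with no pair in~$O(C_s)$.
\end{itemize}
We answer~$1$ if the query is free and~$\xi_{j,v}=1$, and we answer~$0$ otherwise. We then let~$C_{s+1}$ be the premise of~$C_s$ whose literal on~$x_{j,v}$ is falsified by the answer. The path stops at a clause of~$\Iso(H,G)$.

Note that~$C_{s+1}$ is contained in~$C_s$ together with this one literal. By induction, every literal of~$C_s$ is falsified by an answer given before step~$s$, and no two pairs in~$O(C_s)$ conflict. The path therefore ends at an existence clause, say with index~$j^*$. All pairs~$(j^*,v)$ have been answered~$0$, and by regularity none of them was also answered~$1$.

Regularity also shows that the literal~$x_{j^*,v}$ enters the path only once. It belongs to the last clause, so it never leaves. Hence
\begin{equation}\label{eq:monotone}
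Z_{j^*}(C_s)=\{v : (j^*,v) \text{ is queried before step } s\} \qquad \text{for all~$s$.}
\end{equation}

\begin{lemma}\label{lem:events}
There is an outcome of the coins for which the following hold:
\begin{enumerate}[(a)]
\itemsep 0em
\item Every clause~$C$ on the path satisfies~$|O(C)|<r$.
\item For all clauses~$C,C'$ of the refutation and all~$j \in [n]$, fewer than~$r$ vertices in~$\Sp\bigl(Z_j(C')\setminus Z_j(C)\bigr)$ belong to a pair that is answered~$1$.
\item Fewer than~$t$ free queries have index~$j^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
If~$C$ lies on the path, then all coins of pairs in~$O(C)$ equal~$1$. So~(a) fails with probability at most~$S\rho^r$.

A given vertex belongs to a pair with coin~$1$ with probability at most~$n\rho$, independently for different vertices. The sets in~(b) do not depend on the coins, so~(b) fails with probability at most~$S^2n(N^{8\gamma}n\rho)^r$.

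By regularity, each free query inspects a coin that has not been inspected before. For fixed~$j$, the probability that there are at least~$t$ free queries with index~$j$ and that the first~$t$ of them are answered~$0$ is thus at most~$(1-\rho)^t \le N^{-2}$. So~(c) fails with probability at most~$1/N$.

Since~$\rho \le N^{8\gamma}n\rho \le N^{11\gamma-\eps} \le N^{-\eps/2}$, the total failure probability is at most~$2S^2nN^{-\eps r/2}+1/N<1$.
\end{proof}

\subsection{Merging the segments of the path}
Fix an outcome as in Lemma~\ref{lem:events}, and let~$Y$ be the set of pairs answered~$1$. These pairs have distinct vertices and distinct indices, none of which is~$j^*$. So~$|Y|<n$, and the type~$\sigma:=\sigma_{j^*}(Y)$ is well defined, although it may be much larger than~$w$.

Cut the sequence of steps after each answer~$1$. This gives~$m \le n$ consecutive segments. For~$\tau \in [m]$, let~$Z^\tau$ be the set of all~$v$ such that~$(j^*,v)$ is queried in segment~$\tau$. These sets partition~$V$. Let~$O^\tau \subseteq Y$ be the set~$O(C)$ for the first clause~$C$ of segment~$\tau$, so that~$|O^\tau|<r$ by~(a).

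An answer~$0$ adds no negative literal, so every query in segment~$\tau$ is made at a clause~$C$ with~$O(C) \subseteq O^\tau$. If~$v \in Z^\tau \cap V(\sigma_{j^*}(O^\tau))$, then the query of~$(j^*,v)$ is therefore free, unless~$v$ is the vertex of a pair in~$Y$. By~(c) we obtain
\begin{equation}\label{eq:unblocked}
\sum_{\tau \in [m]} \bigl|Z^\tau \cap V(\sigma_{j^*}(O^\tau))\bigr| \le t+n.
\end{equation}

For an interval~$I \subseteq [m]$, define
\[
Z^I:=\bigcup_{\tau \in I}Z^\tau, \qquad \sigma^I:=\sigma|_{\Sp(Z^I)}, \qquad g(I):=f(Z^I,\sigma^I).
\]
By~\eqref{eq:monotone} we have~$Z^I=Z_{j^*}(C')\setminus Z_{j^*}(C)$ for two clauses~$C,C'$, so~(b) gives~$|\sigma^I|<r$. Any restriction~$\sigma'$ of~$\sigma$ that extends~$\sigma^I$ satisfies~$\sigma'|_{\Sp(Z^I)}=\sigma^I$. Hence~\eqref{eq:special} yields
\begin{equation}\label{eq:stable}
\bigl|f(Z^I,\sigma')-g(I)\bigr| \le \err(Z^I) \qquad \text{whenever } \sigma^I \subseteq \sigma' \subseteq \sigma \text{ and } |\sigma'| \le w.
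\end{equation}
We apply this in two ways.

\textbf{Case $I=\{\tau\}$:} Taking~$\sigma':=\sigma^I \cup \sigma_{j^*}(O^\tau)$ and using~$\pi(\sigma') \ge N^{-\gamma}$, we get
\begin{equation}\label{eq:leaf}
g(I) \le N^{\gamma-1}\bigl|Z^\tau \cap V(\sigma_{j^*}(O^\tau))\bigr|+\err(Z^I).
\end{equation}

\textbf{Case $I=I' \cup I''$ with disjoint intervals~$I',I''$:} Take~$\sigma':=\sigma^I \cup \sigma^{I'} \cup \sigma^{I''}$, which has size at most~$3r \le w$. We have~$f(Z^I,\sigma')=f(Z^{I'},\sigma')+f(Z^{I''},\sigma')$, so three applications of~\eqref{eq:stable} give
\begin{equation}\label{eq:merge}
g(I) \le g(I')+g(I'')+\err(Z^I)+\err(Z^{I'})+\err(Z^{I''}).
\end{equation}

Now halve~$[m]$ repeatedly, as evenly as possible. This produces a binary tree of fewer than~$2n$ intervals, with at most~$\log_2 n+2$ levels. On each level the sets~$Z^I$ are disjoint. By~\eqref{def:f}, the intervals of the tree thus satisfy
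\[
\sum_I \err(Z^I) \le N^{-2\gamma}(\log_2 n+2)+2nN^{12\gamma-1}=o(1).
\]
Sum~\eqref{eq:leaf} over the leaves and~\eqref{eq:merge} over the other nodes. Each error term occurs at most twice, so~\eqref{eq:unblocked} gives
\[
g([m]) \le N^{\gamma-1}(t+n)+2\sum_I\err(Z^I)=o(1).
\]
But~$Z^{[m]}=V$, and so~$g([m]) \ge 1/2$ by Lemma~\ref{lem:special}(i). This contradiction completes the proof of Theorem~\ref{thm:regular}. \qed

\section{General resolution: Proof of Theorem~\ref{thm:general}}\label{sec:general}
Set~$\gamma:=1/100$, let~$G$ satisfy Lemma~\ref{lem:special}, and let~$N$ be large. Fix a graph~$H$ with~$n$ vertices and~$\kappa \ge \kappa_0$, where~$\kappa_0=\kappa_0(p)$ is a sufficiently large constant. Note that~$n \le N^\gamma$ and~$\kappa \le \log N$. Choose~$c_1=c_1(p) \in (0,1]$ so small that~$2c_1\log N \le w/64$, and define
\begin{equation}\label{def:parameters}
d:=\lfloor c_1\log\kappa\rfloor, \qquad
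\Lambda:=N^{25d/w}, \qquad
K:=200\,w\Lambda q^{-3d}, \qquad
L:=\Bigl\lfloor\frac{\gamma\log N}{\log K}\Bigr\rfloor.
\end{equation}
Then~$1 \le d \le \log\log N$. Hence~$\log K=\Theta(\log\log N)$ and~$L=\Theta(\log N/\log\log N)$, with implicit constants that depend only on~$p$. Suppose that~$\Iso(H,G)$ has a refutation of length at most~$N^d$. We shall derive a contradiction, which proves the theorem with~$c:=c_1/2$.

\subsection{Candidate sets and pieces}
For a clause~$C$ and an index~$j$, the \emph{candidate set}~$A_j(C)$ consists of all~$v \in V$ such that setting~$x_{j,u}:=\ind{u=v}$ for all~$u$ falsifies every literal of~$C$ with index~$j$. If~$C$ is the resolvent of~$C'$ and~$C''$ on a variable with index~$j$, then
\begin{equation}\label{eq:split}
A_j(C) \subseteq A_j(C') \cup A_j(C'') \qquad\text{and}\qquad A_i(C) \subseteq A_i(C') \cap A_i(C'') \quad\text{for all } i \ne j.
\end{equation}
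Let~$\Sp(C):=\bigcup_j \Sp(A_j(C))$, which has size at most~$N^{9\gamma}$. With~$\eta:=4N^{-2\gamma}$, two applications of~\eqref{eq:special} give
\begin{equation}\label{eq:eta}
\bigl|f(A_j(C),\sigma)-f(A_j(C),\sigma|_{\Sp(C)})\bigr| \le \eta \qquad\text{whenever } |\sigma| \le w.
\end{equation}

A \emph{placement} is a set~$R$ of pairs, no two of which conflict. For~$j \notin \dom R$, write
\[
f_j(C,R):=f\bigl(A_j(C),\sigma_j(R)\bigr) \qquad\text{and}\qquad R^C:=\{(i,u) \in R : u \in \Sp(C)\}.
\]
By~\eqref{eq:eta} we have~$|f_j(C,R)-f_j(C,R^C)| \le \eta$ whenever~$|R| \le w$.

A \emph{piece} is a tuple~$P=(C,Q)$, where~$C$ is a clause of the refutation and~$Q$ is a placement with~$Q=Q^C$ and~$|Q| \le 3d$. Since~$nN^{9\gamma} \le N^{1/10}$, the number~$M$ of pieces satisfies
\begin{equation}\label{eq:M}
M \le N^d\bigl(1+N^{1/10}\bigr)^{3d} \le N^{1.4d}.
\end{equation}

\subsection{Choosing the thresholds}
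We give each index~$j$ a threshold~$\theta_j:=K^{-\ell_j}$, where~$\ell_j \in [L]$. Since~$\theta_j \ge N^{-\gamma}$ and~$K=(\log N)^{O(1)}$, we always have
\begin{equation}\label{eq:theta}
\eta \le \theta_j/K \le \theta_j/16.
\end{equation}
For a piece~$P=(C,Q)$, call an index~$j \notin \dom Q$ \emph{low} if~$f_j(C,Q)<\theta_j$, and \emph{deep} if~$f_j(C,Q)<\theta_j/K$.

\begin{lemma}[Thresholds]\label{lem:filter}
We can choose~$\ell_1,\ldots,\ell_n$ so that every piece with at least~$w/4$ low indices has at least~$w/16$ deep indices.
\end{lemma}
\begin{proof}
Let~$\beta:=(nL)^{-1/(L-1)}$, and choose the~$\ell_j$ independently with~$\Pr(\ell_j \le \ell)=\beta^{L-\ell}$ for~$\ell \in [L]$. By~\eqref{def:kappa} and~\eqref{def:parameters}, there is~$c_2=c_2(p)$ such that
\[
\max\Bigl\{1-\beta,\ \frac1L\Bigr\} \le \zeta:=\frac{\log(nL)}{L-1} \le \frac{c_2}{\kappa} \le 1.
\]
Fix a piece~$(C,Q)$. For~$j \notin \dom Q$, let~$t_j \in \{0,1,\ldots,\infty\}$ be the number of integers~$\ell \ge 1$ with~$f_j(C,Q)<K^{-\ell}$. Then~$j$ is low if and only if~$\ell_j \le t_j$, and deep if and only if~$\ell_j \le t_j-1$. Suppose that the piece violates the conclusion. There are two possibilities.

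\textbf{Case 1: at least~$w/16$ low indices have~$t_j=1$.} An index with~$t_j=1$ is low with probability~$1/(nL)$. So this case has probability at most~$L^{-w/16} \le \zeta^{w/16}$.

\textbf{Case 2: at least~$3w/16$ low indices have~$t_j \ge 2$.} Condition on the set of low indices. Those with~$t_j \ge 2$ independently fail to be deep, with probability~$1-\beta$ if~$t_j \le L$ and with probability~$0$ otherwise. Among the first~$3w/16$ of them, at least~$w/8$ must fail to be deep. So this case has probability at most~$2^w\zeta^{w/8}$.

By~\eqref{eq:M} and the choice of~$c_1$ we have~$M \le \kappa^{w/64}$. The probability that some piece violates the conclusion is therefore at most~$\kappa^{w/64}\,2^{w+1}(c_2/\kappa)^{w/16}$, which is less than~$1$ for large~$\kappa_0$.
\end{proof}

From now on we fix thresholds as in Lemma~\ref{lem:filter}.

\subsection{A potential that survives forgetting}
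A pair~$(j,v)$ \emph{hits} the piece~$P=(C,Q)$ if~$j$ is deep for~$P$ and~$v \in A_j(C) \cap V(\sigma_j(Q))$. Define
\[
\lambda_P(j,v):=1+\Lambda\,\ind{(j,v) \text{ hits } P}+N^{1/2}\,\ind{v \in \Sp(C)}
\qquad\text{and}\qquad
\Psi(R):=\sum_{P}\ \prod_{(j,v) \in R}\lambda_P(j,v),
\]
where the sum is over all pieces. Note that~$\Psi(\emptyset)=M$. We call a placement~$R$ \emph{safe} if
\begin{equation}\label{def:safe}
\Psi(R') \le M\bigl(1+|R'|/w\bigr) \qquad\text{for all } R' \subseteq R.
\end{equation}
The empty placement is safe, and so is every subset of a safe placement. If~$R$ is safe and~$|R| \le w$, then~$\Psi(R) \le 2M \le N^{1.5d}$. Looking at a single summand of~$\Psi(R)$, it follows that
\begin{align}
|R^C| &\le 3d && \text{for every clause~$C$ of the refutation,} \label{eq:fewspecial}\\
\bigl|\{(j,v) \in R : (j,v) \text{ hits } P\}\bigr| &\le 1.5w/25<w/16 && \text{for every piece~$P$.} \label{eq:fewhits}
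\end{align}

\begin{lemma}[Safe extension]\label{lem:extend}
Let~$R$ be a safe placement with~$|R| \le w/2$, let~$D$ be a clause of the refutation, and let~$j \notin \dom R$ satisfy~$f_j(D,R) \ge \theta_j/8$. Then there is~$v \in A_j(D)\setminus\Sp(D)$ such that~$R \cup \{(j,v)\}$ is a safe placement.
\end{lemma}
\begin{proof}
Choose~$v$ uniformly from~$B:=A_j(D) \cap V(\sigma_j(R))$, so that~$R \cup \{(j,v)\}$ is a placement. By assumption,
\begin{equation}\label{eq:B}
|B| \ge \pi(\sigma_j(R))\,N\theta_j/8 \ge N^{1-2\gamma}/8.
\end{equation}
In particular, $\Pr(v \in \Sp(C)) \le 8N^{11\gamma-1}$ for every clause~$C$.

Next we bound the probability that~$(j,v)$ hits a given piece~$P=(C,Q)$. We may assume that~$j$ is deep for~$P$. We may also assume that the types~$\sigma_j(Q)$ and~$\sigma_j(R)$ agree on their common vertices, since otherwise no hit is possible. Their union~$\sigma$ has size at most~$3d+w/2 \le w$, and a hit requires~$v \in A_j(C) \cap V(\sigma)$.

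By~\eqref{eq:fewspecial}, the type~$\sigma|_{\Sp(C)}=\sigma_j(Q) \cup \sigma_j(R^C)$ extends~$\sigma_j(Q)$ by at most~$3d$ vertices. Adding one vertex to a type increases~$f$ by a factor of at most~$1/q$. Using~\eqref{eq:eta} and~\eqref{eq:theta}, we infer that
\[
f(A_j(C),\sigma) \le q^{-3d}f_j(C,Q)+\eta \le 2q^{-3d}\theta_j/K.
\]
Since~$\pi(\sigma) \le \pi(\sigma_j(R))$, it follows from~\eqref{eq:B} that
\[
\Pr\bigl((j,v) \text{ hits } P\bigr) \le \frac{\pi(\sigma)N f(A_j(C),\sigma)}{|B|} \le \frac{16q^{-3d}}{K}=\frac{0.08}{w\Lambda}.
\]
Altogether, $\E\lambda_P(j,v)-1 \le 0.08/w+8N^{11\gamma-1/2} \le 1/(10w)$ for every piece~$P$.

The nonnegative increment~$\Psi(R \cup \{(j,v)\})-\Psi(R)$ thus has expectation at most~$\Psi(R)/(10w) \le M/(5w)$. By Markov's inequality, there is~$v \in B\setminus\Sp(D)$ for which it is at most~$M/w$. As all factors~$\lambda_P$ are at least~$1$, for every~$R' \subseteq R$ we then have
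\[
\Psi(R' \cup \{(j,v)\})-\Psi(R')=\sum_P\bigl(\lambda_P(j,v)-1\bigr)\prod_{(i,u) \in R'}\lambda_P(i,u)
\le \Psi(R \cup \{(j,v)\})-\Psi(R) \le \frac Mw .
\]
Hence~\eqref{def:safe} holds for all subsets of~$R \cup \{(j,v)\}$.
\end{proof}

\subsection{Putting things together}
For~$\alpha>0$, we say that a safe placement~$R$ with~$|R| \le w/2$ is an \emph{$\alpha$-witness} for the clause~$C$ if
\[
v \in A_j(C) \quad\text{for all } (j,v) \in R, \qquad\text{and}\qquad f_j(C,R) \ge \alpha\theta_j \quad\text{for all } j \notin \dom R.
\]
A resolution step can halve the parameter~$\alpha$. The next lemma restores it.

\begin{lemma}[Restoring the witness]\label{lem:restore}
If a clause~$C$ of the refutation has a $\frac14$-witness, then it has a $\frac12$-witness.
\end{lemma}
\begin{proof}
Let~$R$ be a $\frac14$-witness, and set~$Q:=R^C$. By~\eqref{eq:fewspecial}, $P:=(C,Q)$ is a piece. Let~$J$ be its set of low indices. By~\eqref{eq:eta} and~\eqref{eq:theta},
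\begin{equation}\label{eq:notdeep}
f_j(C,Q) \ge \theta_j/4-\eta \ge 3\theta_j/16 \qquad\text{for all } j \notin \dom R.
\end{equation}
So every deep index~$j$ lies in~$\dom R$. The corresponding pair~$(j,v) \in R$ hits~$P$, because~$v \in A_j(C)$ and~$Q \cup \{(j,v)\}$ is a placement. By~\eqref{eq:fewhits} there are fewer than~$w/16$ deep indices, and Lemma~\ref{lem:filter} gives~$|J|<w/4$.

Delete from~$R$ all pairs whose index is not in~$J \cup \dom Q$. Then use Lemma~\ref{lem:extend} with~$D=C$ to add a pair for each~$j \in J\setminus\dom R$, one at a time. Throughout this process the current placement~$R'$ is safe, and it satisfies~$|R'| \le 3d+w/4 \le w/2$ and~$(R')^C=Q$. By~\eqref{eq:notdeep}, the next index~$j$ therefore has~$f_j(C,R') \ge f_j(C,Q)-\eta \ge \theta_j/8$, as Lemma~\ref{lem:extend} requires.

The final placement~$R^*$ has~$\dom R^*=J \cup \dom Q$. Any other index~$j$ is not low, so~$f_j(C,R^*) \ge \theta_j-\eta \ge \theta_j/2$. Hence~$R^*$ is a $\frac12$-witness.
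\end{proof}

All candidate sets of the empty clause equal~$V$, so the empty placement is a $\frac14$-witness for it. Let~$C$ be the first clause of the refutation that has a $\frac14$-witness. By Lemma~\ref{lem:restore}, it has a $\frac12$-witness~$R$.

\textbf{Case 1: $C$ is the resolvent of~$C'$ and~$C''$ on a variable with index~$j$.} If~$(j,v) \in R$ for some~$v$, then by~\eqref{eq:split} one of~$A_j(C')$ and~$A_j(C'')$ contains~$v$. If~$j \notin \dom R$, then one of them contains at least half of~$A_j(C) \cap V(\sigma_j(R))$. The other candidate sets can only grow. So~$R$ is a $\frac14$-witness for~$C'$ or~$C''$, which contradicts the choice of~$C$.

\textbf{Case 2: $C$ is a clause of~$\Iso(H,G)$.} A clause with a witness has no empty candidate set. So~$C=\neg x_{i,u} \vee \neg x_{j,v}$ for conflicting pairs with~$i \ne j$, and we have~$A_i(C)=\{u\}$ and~$A_j(C)=\{v\}$. If~$j \notin \dom R$, then~$f_j(C,R) \le N^{\gamma-1}<\theta_j/2$, which is impossible. Thus~$(j,v) \in R$, and likewise~$(i,u) \in R$. This contradicts that~$R$ is a placement.

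This completes the proof of Theorem~\ref{thm:general}. \qed

\section{Concluding remarks}
We have shown that the induced subgraph isomorphism problem in a dense random target stays hard for resolution-based search long after the threshold~\eqref{eq:SWZ}. Our bounds concern the encoding~$\Iso(H,G)$ and resolution. They do not cover solvers that also use counting arguments. The main remaining question is whether our two theorems have a common strengthening.

\begin{problem}[General resolution]\label{prb:general}
Show that, for some constant~$\eps>0$ and~$n=\lfloor N^{\eps}\rfloor$, whp every resolution refutation of~$\Iso(K_n,G_{N,1/2})$ has length~$N^{\Omega(\log N)}$.
\end{problem}
A superpolynomial bound would already be interesting. In Lemma~\ref{lem:filter} there are only about~$\log N/\log\log N$ possible thresholds, and the probability of the earliest one must be about~$1/n$ or smaller. This causes both limitations of Theorem~\ref{thm:general}.

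\begin{problem}[Equal sizes]
Determine the resolution complexity of~$\Iso(H,G)$ when~$H$ and~$G$ are independent copies of~$G_{N,1/2}$.
\end{problem}
The upper bound~$N^{O(\log N)}$ from the proof of Corollary~\ref{cor:random} still applies. However, the union bound in Lemma~\ref{lem:events}(b) needs~$n$ to be polynomially smaller than~$N$.

\appendix
\section{Proof of Lemma~\ref{lem:special}: Pseudorandom properties}\label{apx:pseudo}
\begin{proof}[Proof of Lemma~\ref{lem:special}]
For a type~$\sigma$ with~$|\sigma| \le w$, the variable~$|V(\sigma)|$ is binomial with mean~$\pi(\sigma)(N-|\sigma|) \ge N^{1-\gamma}/2$. There are~$N^{O(\log N)}$ such types, so~(i) follows from a Chernoff bound.

Turning to~(ii), for~$T \subseteq V$ and~$v \in V$ let
\[
z_T(v):=\prod_{u \in T}\bigl(\ind{uv \in E(G)}-p\bigr) \in [-1,1].
\]
Call a nonempty set~$T$ of at most~$w$ vertices \emph{biased for~$Z$} if~$\bigl|\sum_{v \in Z}z_T(v)\bigr| \ge N^{-3\gamma}|Z|$. Call a sequence~$T_1,\ldots,T_s$ \emph{expanding} if each~$T_i$ contains a vertex~$u_i \notin T_1 \cup \dots \cup T_{i-1}$. Set~$s:=\lceil N^{7\gamma}\rceil$. We claim that whp no set~$Z$ with~$|Z| \ge N^{11\gamma}$ has an expanding sequence of~$s$ biased sets.

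To see this, fix~$Z$, an expanding sequence~$T_1,\ldots,T_s$, and signs~$e_1,\ldots,e_s \in \{-1,1\}$. Let~$Z':=Z\setminus\bigcup_iT_i$, so that~$|Z\setminus Z'| \le ws \le N^{-3\gamma}|Z|/2$. If each~$T_i$ is biased for~$Z$ with sign~$e_i$, then
\begin{equation}\label{eq:biased}
\sum_{i \in [s]}\sum_{v \in Z'}e_i\,z_{T_i}(v) \ge N^{-3\gamma}s|Z|/2.
\end{equation}
Order the summands first by~$i$ and then by~$v$. The potential edge~$u_iv$ affects no summand before~$e_iz_{T_i}(v)$, and this summand has mean zero given all other potential edges. The summands are therefore martingale differences, each bounded by~$1$. By the Azuma--Hoeffding inequality, \eqref{eq:biased} holds with probability at most
\[
\exp\bigl(-N^{-6\gamma}s|Z|/8\bigr) \le \exp\bigl(-(N^{\gamma}|Z|+N^{5\gamma}s)/16\bigr).
\]
For each value of~$|Z|$ there are at most~$N^{|Z|+2ws}$ choices of~$Z$, the sets and the signs. A union bound proves the claim.

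Assume that the claim holds. If~$|Z|<N^{11\gamma}$, set~$\Sp(Z):=\emptyset$. Both terms in~\eqref{eq:special} then lie in~$[0,N^{12\gamma-1}]$, and there is nothing to prove. Otherwise let~$\Sp(Z)$ be the union of a longest expanding sequence of sets that are biased for~$Z$. Then~$|\Sp(Z)| \le ws \le N^{8\gamma}$, and~$\Sp(Z)$ contains every set that is biased for~$Z$.

Let~$\sigma:U \to \{0,1\}$ be a type with~$|U| \le w$. Put~$b_u:=1/p$ if~$\sigma(u)=1$ and~$b_u:=-1/(1-p)$ if~$\sigma(u)=0$, and let~$b_T:=\prod_{u \in T}b_u$. For~$v \notin U$ we have
\[
\frac{\ind{v \in V(\sigma)}}{\pi(\sigma)}=\prod_{u \in U}\bigl(1+b_uz_{\{u\}}(v)\bigr)=\sum_{T \subseteq U}b_Tz_T(v),
\qquad\text{where}\qquad \sum_{T \subseteq U}|b_T| \le (2/q)^w \le N^{\gamma}.
\]
Summing over~$v \in Z$, and accounting for the at most~$w$ vertices in~$U$, gives
\[
\biggl|f(Z,\sigma)-\frac1N\sum_{T \subseteq U}b_T\sum_{v \in Z}z_T(v)\biggr| \le wN^{\gamma-1}.
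\]
The same estimate holds for~$\sigma|_{\Sp(Z)}$, with the sum restricted to~$T \subseteq U \cap \Sp(Z)$. The remaining sets~$T$ are not biased for~$Z$. Hence
\[
\bigl|f(Z,\sigma)-f(Z,\sigma|_{\Sp(Z)})\bigr| \le N^{\gamma}\cdot N^{-3\gamma}\,\frac{|Z|}{N}+2wN^{\gamma-1} \le \err(Z),
\]
which completes the proof.
\end{proof}

\end{document}
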